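\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
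\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\ub}{\underline{\fb}}
\newcommand{\un}{\underline{\fn}}
\newcommand{\rs}{\mathrm{rs}}

\title{On the commuting scheme and Frobenius splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a field in which the order of the Weyl group is invertible. We give a short proof that the commuting schemes of $G$ and of its Lie algebra are normal and Cohen--Macaulay. This contains the theorem of Sempliner and Yang, who derived it from the categorical local Langlands correspondence. We use instead a Frobenius splitting of the Grothendieck--Springer resolution and its trace map. One step is a Bernstein inequality valid for all smooth Frobenius split varieties.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

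Let $G$ be a connected reductive group over a field $k$, with Lie algebra $\fg$ and absolute Weyl group $W$. Its two commuting schemes are
\[
 \Comm_\fg=\{(x,y)\in\fg\times\fg\mid [x,y]=0\},\qquad
 \Comm_G=\{(g,h)\in G\times G\mid ghg^{-1}=h\},
\]
with the scheme structures given by these equations. Irreducibility of $\Comm_\fg$ was proved by Motzkin--Taussky \cite{MT} for $\mathfrak{gl}_n$, by Richardson \cite{Ric} in characteristic zero, and by Levy \cite{Lev} in good characteristic under mild hypotheses. The question whether it is reduced and Cohen--Macaulay is usually attributed to Artin and Hochster. In characteristic zero, Ginzburg \cite{Gin} proved that the normalization of the underlying variety is Cohen--Macaulay, and Li--Nadler--Yun \cite{LNY} proved that the ring of invariant functions is reduced.

Sempliner and Yang \cite[Theorem 1.2]{SY} recently showed that both schemes are normal and Cohen--Macaulay if the characteristic is zero or exceeds the Coxeter number of each simple factor, excluding $19$ for $E_7$ and $31$ for $E_8$. Their proof passes through Zhu's unipotent categorical Langlands correspondence, the modular equivalences of Bezrukavnikov--Riche, and the modular representations of finite reductive groups. Proofs for Lie algebras are also put forward in the preprints \cite{Cha} (characteristic zero) and \cite{SXY} ($\mathfrak{gl}_n$), and Goyal \cite{Goy} treats $\fg_2$ by computer. We prove the following without using any of these results.

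\begin{thm}[Theorems \ref{thm:Lie} and \ref{thm:group}]\label{thm:main}
If $|W|$ is invertible in $k$, then $\Comm_\fg$ and $\Comm_G$ are normal and Cohen--Macaulay.
\end{thm}

The order of $W$ is the product of its fundamental degrees, and each degree is at most the Coxeter number of its simple factor. So Theorem \ref{thm:main} contains \cite[Theorem 1.2]{SY}. The larger range of primes is the one which \cite{SY} reaches conditionally on statements in local geometric Langlands. We make no claim about primes dividing $|W|$.

Here is the plan of the proof. It is enough to treat $\fg$, and to work in positive characteristic. Let $B$ be a Borel subgroup, $\fb$ its Lie algebra, and $\fn$ the Lie algebra of its unipotent radical. On $Y=G\times^B(\fb\times\fb)$ the commutator is a section of the vector bundle with fiber $\fn$. Let $K_\fn$ be its Koszul complex. We prove two things.
\begin{enumerate}
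 \item $R\Gamma(Y,K_\fn)$ is a module $M$ placed in degree $0$. As this complex is self-dual, $M$ is Cohen--Macaulay (Proposition \ref{prop:vanishing}).
 \item The coordinate ring of $\Comm_\fg$ is a direct summand of $M$ (Proposition \ref{prop:summand}).
\end{enumerate}
Hence $\Comm_\fg$ is Cohen--Macaulay, and normality follows from Serre's criterion. The retraction in (2) is $|W|^{-1}$ times a map built from the Grothendieck trace of $G\times^B\fb\to\fg$. For (1), the cohomology in nonzero degrees is easily seen to have support of dimension less than $\dim\fg+\operatorname{rank}\fg$. The next theorem shows that a nonzero cohomology module cannot be that small.

\begin{thm}[proved in \S\ref{sec:Bernstein}]\label{thm:Bernstein}
Let $X$ be a smooth Frobenius split variety over an algebraically closed field $k$ of characteristic $p>0$, and let $f=(f_1,\dots,f_N)\colon X\to\mathbb{A}^N$ be proper. Let $R=k[z_1,\dots,z_N,\xi_1,\dots,\xi_N]$ act on the complex
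\[
 \cK=\Big(\Omega_X^\bullet[\xi_1,\dots,\xi_N],\ \sum_j\xi_j\,df_j\wedge\Big),
\]
with $z_j$ acting by $f_j$. Then every nonzero $H^m(X,\cK)$ is a finitely generated $R$-module of Krull dimension at least $N$.
\end{thm}

\begin{rmk}
In characteristic zero the complex $K_\fn$, its relation to $\cK$, and statement (1) are due to Ginzburg \cite{Gin}, who uses Saito's Hodge modules. So in that case the only further ingredient needed for Cohen--Macaulayness is Proposition \ref{prop:summand}. Theorem \ref{thm:Bernstein} replaces Hodge theory, and has no restriction on $p$.
\end{rmk}

\subsection{Notation and conventions}
Normality and the Cohen--Macaulay property descend along field extensions, so from now on $k$ is algebraically closed. Its characteristic is $p\geq0$. Cohomology of a complex of sheaves means hypercohomology. Vector bundles keep their names after pullback. A subscript on a group or Lie algebra denotes a centralizer.

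\subsection{Tool and computational resource disclosure}
This article was written by an AI model, Claude. No step depends on a computer calculation.

\subsection{Acknowledgments}
Besides Ginzburg's work, several ideas are borrowed. The plan of realizing the structure sheaf as a summand of a Cohen--Macaulay coherent Springer sheaf is that of \cite[\S3.4]{SY}. The codimension estimate in Lemma \ref{lem:dim} and the use of Jordan decomposition and quasi-logarithms in \S\ref{sec:group} adapt \cite[\S5]{SY}. Proposition \ref{prop:summand} was suggested by pullback and pushforward in Hochschild homology, a viewpoint on coherent Springer sheaves developed in \cite{BZCHN}. At $\xi=0$, Proposition \ref{prop:Theta} is Petrov's decomposition of the de Rham complex of a Frobenius split variety \cite{Pet}, which builds on observations of Bhatt and Vologodsky. The count in \S\ref{sec:count} is modelled on Deligne--Illusie \cite{DI}, whose method was extended to twisted de Rham complexes by Ogus--Vologodsky \cite{OV}.

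\section{Preliminaries}

\subsection{Koszul complexes}
For a section $s$ of a vector bundle $E$ of rank $e$, let $K(E,s)$ be the complex $\Lambda^\bullet E^\vee$, in degrees $[-e,0]$, whose differential is contraction with $s$. It has the usual self-duality
\begin{equation}\label{eq:Koszul}
 K(E,s)^\vee\simeq(\Lambda^\bullet E,\,s\wedge)\simeq K(E,s)\otimes\det E\,[-e].
\end{equation}

\begin{lemma}\label{lem:Koszul}
\begin{enumerate}
 \item Let $0\to E_1\to E\to E_2\to0$ be an exact sequence of vector bundles. Suppose the image of $s$ in $E_2$ is a regular section with zero scheme $Z$. Then $s|_Z$ lies in $E_1|_Z$, and restriction $K(E,s)\to K(E_1|_Z,s|_Z)$ is a quasi-isomorphism.
 \item If $u\colon E\to E'$ is a map of vector bundles of equal rank, there is a map of complexes
 \[
  K(E,s)\to K(E',u(s))\otimes\det E'\otimes(\det E)^{-1}
 \]
 which equals $\det u$ in degree $0$.
\end{enumerate}
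\end{lemma}
\begin{proof}
For (1), split the sequence locally and write $s=(s_1,s_2)$. Then $K(E,s)=K(E_1,s_1)\otimes K(E_2,s_2)$, and the second factor resolves $\cO_Z$. For (2), apply \eqref{eq:Koszul} to $\Lambda^\bullet u\colon(\Lambda^\bullet E,s\wedge)\to(\Lambda^\bullet E',u(s)\wedge)$.
\end{proof}

\subsection{Simple groups}\label{sec:Lie facts}
In this subsection $G$ is simple of adjoint type and $|W|\in k^\times$. Thus $p$ is zero or an odd very good prime. Fix a maximal torus $T\subset B$, identify its Lie algebra $\ft$ with $\fb/\fn$, and put $n=\dim\fg$ and $r=\dim\ft$.

There is a representation $\rho$ of $G$ for which the form $\langle x,y\rangle=\tr(d\rho(x)d\rho(y))$ on $\fg$ is nondegenerate. In exceptional types take the adjoint representation, since the Killing form is nondegenerate in good characteristic \cite[I, \S\S4--5]{SS}. In type $B$ take the natural representation $V$. In types $A,C,D$ take $V\otimes V^\vee$: its trace form is $2\dim V$ times that of $V$, and every prime factor of $2\dim V$ divides $|W|$. The form satisfies $\fn^\perp=\fb$, so it identifies $(\fg/\fb)^\vee$ with $\fn$.

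An element $x\in\fg$ is \emph{regular} if $\dim\fg_x=r$, and $\fg^\rs$ denotes the dense open set of regular semisimple elements. We use the following standard facts, for which see \cite[\S\S2, 7, 8, 13]{Jan}.
\begin{enumerate}
 \item[(a)] For all $x\in\fg$ we have $\dim G_x=\dim\fg_x$. For $z\in\ft$, the group $L=G_z^\circ$ is a Levi subgroup with Lie algebra $\fl=\fg_z$. It has finitely many nilpotent orbits. If it has semisimple rank $j$, then the center $\fz$ of $\fl$ has dimension $r-j$ and is centralized by $L$.
 \item[(b)] The map $\pi\colon G\times^B\fb\to\fg$ is proper, and is finite \'etale of degree $|W|$ over $\fg^\rs$.
 \item[(c)] The nilpotent cone is normal and is resolved by $G\times^B\fn\simeq T^*(G/B)$. In particular $k[\fg]\to\Gamma(G\times^B\fn,\cO)$ is surjective.
\end{enumerate}

\begin{lemma}\label{lem:dim}
\begin{enumerate}
 \item The locus in $\Comm_\fg$ where $x\notin\fg^\rs$ has dimension at most $n+r-1$.
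 \item The singular locus of $\Comm_\fg$ has dimension at most $n+r-2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(x,y)$ be a commuting pair. After conjugation, $x$ has Jordan decomposition $z+e$ with $z\in\ft$. In the notation of (a), we have $e\in\fl$, $y\in\fg_x=\fl_e$ and $\dim L_e=\dim\fl_e$. So $(x,y)$ lies in the image $C_{L,e}$ of
\[
 G\times^{L_e}\big((e+\fz)\times\fl_e\big)\to\Comm_\fg .
\]
There are finitely many sets $C_{L,e}$, and each is irreducible of dimension at most $n+r-j$. If $x\notin\fg^\rs$ then $j\geq1$, which proves (1).

Over the open set of regular $x$ the map $\operatorname{ad}x$ has constant rank. There $\Comm_\fg$ is a vector bundle, hence smooth. The same holds with $y$ in place of $x$. So it suffices to bound the locus where neither is regular. The sets with $j\geq2$ are small enough. If $j=1$ and $x$ is not regular, then $e=0$. The set $C_{L,0}$ contains pairs with $y\in\ft$ regular, so the pairs with $y$ not regular form a proper closed subset of it. This proves (2).
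\end{proof}

\section{A Bernstein inequality}\label{sec:Bernstein}

This section proves Theorem \ref{thm:Bernstein}, whose notation we keep. Write $\cO=\cO_X$ and $n=\dim X$. Let $X'$ be the Frobenius twist of $X$, that is, the space $X$ with the sheaf of rings $\cO^p$ of $p$-th powers, and let $d'$ be its exterior derivative. A Frobenius splitting is an $\cO^p$-linear map $\sigma\colon\cO\to\cO^p$ with $\sigma(1)=1$. Put $\phi=\sum_j\xi_jf_j$. We compare $\cK=(\Omega_X^\bullet[\xi],d\phi\wedge)$ with
\[
 \cL=\big(\Omega_X^\bullet[\xi],\ d+d\phi\wedge\big)
 \qquad\text{and}\qquad
 \cK'=\Big(\Omega_{X'}^\bullet[\xi],\ \sum_j\xi_j^p\,d'(f_j^p)\wedge\Big).
\]
All three are bounded complexes of locally free $\cO^p[\xi]$-modules of finite rank. Since $f$ is proper, their cohomology modules are finitely generated over the subring
\[
 S=k[z_1^p,\dots,z_N^p,\xi_1,\dots,\xi_N]\subset R .
\]

\subsection{The twisted de Rham complex}

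\begin{prop}\label{prop:Theta}
The $S$-modules $H^m(X,\cL)$ and $H^m(X,\cK')$ become isomorphic after localization at the origin.
\end{prop}
\begin{proof}
Let $\cD_X$ be the sheaf of crystalline differential operators. In \'etale coordinates $x_1,\dots,x_n$ it is $\bigoplus_{a\in\mathbb{N}^n}\cO\partial^a$. Its center $\cZ_X$ is locally $\cO^p[\partial_1^p,\dots,\partial_n^p]$. Globally $\cZ_X=\operatorname{Sym}_{\cO^p}T_{X'}$, where the $\partial_i^p$ correspond to the basis dual to the $d'(x_i^p)$; see \cite[\S1.3]{BMR}. Put $\cD=\cD_X[\xi]$ and $\cZ=\cZ_X[\xi]$.

Let $\cE$ be the $\cD$-module $\cO[\xi]$ on which a vector field $\partial$ acts by $\partial+\partial(\phi)$, and write $\nabla_i=\partial_i+\partial_i(\phi)$. The derivation $\partial_i^p$ of $\cO$ is zero, so Jacobson's formula gives
\[
 \nabla_i^p=\partial_i^p+\partial_i^{p-1}(\partial_i\phi)+(\partial_i\phi)^p=\sum_j\xi_j^p(\partial_if_j)^p\in\cO^p[\xi].
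\]
Therefore $\cE'=\cO^p[\xi]$ is a $\cZ$-submodule of $\cE$, and \emph{the splitting $\sigma\colon\cE\to\cE'$ is $\cZ$-linear}. Likewise $\cO^p[\xi]$, with $\partial_i^p$ acting by zero, is a $\cZ$-submodule of the standard $\cD$-module $\cO[\xi]$. We have the Spencer and Koszul resolutions
\[
 \cD\otimes_\cO\Lambda^\bullet T_X\to\cO[\xi],\qquad
 \cZ\otimes_{\cO^p}\Lambda^\bullet T_{X'}\to\cO^p[\xi].
\]
Locally they are the Koszul complexes of right multiplication by the $\partial_i$ and by the $\partial_i^p$. They give the two outer identifications in
\[
 \Theta\colon\ \cL\simeq R\sHom_\cD(\cO[\xi],\cE)\to R\sHom_\cZ(\cO[\xi],\cE)\to R\sHom_\cZ(\cO^p[\xi],\cE')\simeq\cK' .
\]
The first arrow is restriction of scalars. The second is induced by the inclusion $\cO^p[\xi]\subset\cO[\xi]$ and by $\sigma$. Thus $\Theta$ is a globally defined morphism in the derived category of $\cO^p[\xi]$-modules.

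We compute $\Theta$ in coordinates. For $I\subset\{1,\dots,n\}$ let $e_I$ and $e'_I$ be the basis vectors of $\Lambda^\bullet T_X$ and $\Lambda^\bullet T_{X'}$, dual to $dx_I$ and $d'x^p_I$. The rule $e'_I\mapsto\big(\prod_{i\in I}\partial_i^{p-1}\big)\otimes e_I$ is a $\cZ$-linear chain map from the second resolution to the first, and it lifts the inclusion. So $\Theta$ is locally represented by
\[
 g\,dx_I\longmapsto\sigma\Big(\Big(\prod_{i\in I}\nabla_i^{p-1}\Big)g\Big)\,d'x_I^p .
\]
Now set $\xi=0$. Then $\cK'$ has zero differential and $\cL$ is the de Rham complex. By Cartier's theorem \cite[Theorem 7.2]{Kat}, the cohomology sheaves of the latter are free over $\cO^p$ on the classes of $\big(\prod_{i\in I}x_i^{p-1}\big)dx_I$. The formula sends such a class to $\pm d'x_I^p$, because $(p-1)!=-1$ and $\sigma(1)=1$. Hence $\Theta\otimes^L_{k[\xi]}k$ is an isomorphism.

The cone $C$ of $R\Gamma(X,\Theta)$ therefore satisfies $C\otimes^L_{k[\xi]}k=0$. Its cohomology is bounded and finitely generated over $S$. By Nakayama's lemma, $C$ vanishes after localization at the origin.
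\end{proof}

\subsection{Proof of Theorem \ref{thm:Bernstein}}\label{sec:count}
Suppose that $H=H^m(X,\cK)$ is nonzero, of dimension $e$. Grade $\cK$ by giving each $\xi_j$ degree $1$ and $\Omega_X^i$ degree $-i$. Then $H$ is graded, so each component of its support is stable under scaling $\xi$ and contains a point with $\xi=0$. Adding a constant to $f$, we may assume that an $e$-dimensional component passes through the origin. With $\fm=(z,\xi)\subset R$, the Hilbert--Samuel multiplicity
\[
 \mu_0=\lim_{a\to\infty}\frac{e!}{a^e}\dim_kH/\fm^aH
\]
is then finite and positive. Let $\fa=(z_1^p,\dots,z_N^p,\xi_1^p,\dots,\xi_N^p)\subset S$. For a finitely generated $S$-module $Q$ put
\[
 \mu(Q)=\lim_{a\to\infty}\frac{e!}{a^e}\dim_kQ/\fa^aQ\ \in[0,\infty].
\]
This depends only on the localization of $Q$ at the origin. It is additive in short exact sequences of modules of dimension at most $e$ \cite[Theorem 14.6]{Mat}. We compute it for our three complexes.

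First, $\fm^{pa+2Np}\subset\fa^aR\subset\fm^{pa}$, so
\begin{equation}\label{eq:mu1}
 \mu(H)=p^e\mu_0 .
\end{equation}

Second, over $k[z^p,\xi^p]$ the complex $\cK'$ is a direct sum of $p^N$ copies of its subcomplex $\Omega_{X'}^\bullet[\xi^p]$. The $p$-th power map identifies $\cK$ with this subcomplex, semilinearly over the ring isomorphism $R\to k[z^p,\xi^p]$. That isomorphism carries $\fm$ to $(z^p,\xi^p)$. As $k$ is perfect, we get
\begin{equation}\label{eq:mu2}
 \mu(H^m(X,\cK'))=p^N\mu_0 .
\end{equation}

Third, $\cL$ degenerates to $\cK$. Consider $\cL_\hbar=(\Omega_X^\bullet[\xi,\hbar],\hbar d+d\phi\wedge)$, graded as above with $\deg\hbar=1$. Then $H_\hbar=H^m(X,\cL_\hbar)$ is a finitely generated graded $S[\hbar]$-module. The long exact sequence for multiplication by $\hbar$ embeds $H_\hbar/\hbar H_\hbar$ in $H$. The one for $\hbar-1$ gives $H_\hbar/(\hbar-1)H_\hbar=H^m(X,\cL)$, because $\hbar-1$ is injective on every graded module. Each $H_\hbar/\fa^aH_\hbar$ is a finitely generated graded $k[\hbar]$-module, so its fiber at $\hbar=1$ is no larger than its fiber at $\hbar=0$. Hence
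\begin{equation}\label{eq:mu3}
 \mu(H^m(X,\cL))\leq\mu(H_\hbar/\hbar H_\hbar)\leq\mu(H).
\end{equation}

By Proposition \ref{prop:Theta}, the left sides of \eqref{eq:mu2} and \eqref{eq:mu3} agree. With \eqref{eq:mu1} this gives $p^N\mu_0\leq p^e\mu_0$, and so $e\geq N$. \qed

\section{The Grothendieck--Springer resolution}

In this section $G$ is as in \S\ref{sec:Lie facts} and $p>0$. Write $\ub$ and $\un$ for the vector bundles on $G/B$ with fibers $\fb$ and $\fn$. Thus $\Omega_{G/B}=\un$, and $\ub/\un$ is the trivial bundle with fiber $\ft$. Put
\[
 X=G\times^B\fb,\qquad Y=G\times^B(\fb\times\fb)\subset X\times\fg,\qquad P=k[\fg\times\fg],\qquad A=k[\Comm_\fg].
\]
Besides $\pi\colon X\to\fg$ there is the smooth $G$-invariant map $\nu\colon X\to\ft$ induced by $\fb\to\fb/\fn$. The canonical bundles are
\[
 \omega_X=\det\un\otimes(\det\ub)^{-1}\simeq\cO_X,\qquad
 \omega_Y=\det\un\otimes(\det\ub)^{-2}\simeq(\det\un)^{-1}.
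\]

\subsection{Frobenius splitting}
Kumar, Lauritzen and Thomsen proved that $T^*(G/B)$ is Frobenius split whenever $p$ is good for $G$; see \cite{KLT} or \cite[\S5.1]{BK}.

\begin{lemma}\label{lem:split}
The variety $X$ is Frobenius split.
\end{lemma}
\begin{proof}
On a smooth variety, $\sHom_{\cO^p}(\cO,\cO^p)$ is an $\cO$-module under precomposition, isomorphic to $\omega^{1-p}$. In \'etale coordinates it is generated by the map which extracts the coefficient of $(x_1\cdots x_n)^{p-1}$ in the $\cO^p$-basis $\{x^a:0\leq a_i<p\}$; see \cite[\S1.3]{BK}. Since $\omega_X$ is trivial, there is a global generator $\theta$ on $X$.

Let $\nu_1,\dots,\nu_r$ be the components of $\nu$, and put $\delta=(\nu_1\cdots\nu_r)^{p-1}$. Using coordinates which include the $\nu_i$, we see that $\theta(\delta\,\cdot)$ induces a generator of the same module on $X_0=\nu^{-1}(0)\simeq T^*(G/B)$. So a splitting of $X_0$ is induced by $\theta(\delta g_0\,\cdot)$ for some function $g_0$ on $X_0$. By \S\ref{sec:Lie facts}(c), $g_0$ extends to a function $g$ on $X$. Then $\sigma=\theta(\delta g\,\cdot)$ is $\cO^p$-linear, and $\sigma(1)$ equals $1$ on $X_0$, which contains the zero section of $X\to G/B$.

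Grade functions on $X$ by their degree along the fibers. The degree-preserving part of $\sigma$ is still $\cO^p$-linear. It sends $1$ to the degree zero part of $\sigma(1)$, which is $1$.
\end{proof}

\subsection{Vanishing}
On $Y$ the commutator $[x,y]$ is a section of $\un\subset\ub$. Define
\[
 K_\fn=K(\un,[x,y]),\qquad K_\fb=K(\ub,[x,y]),\qquad M=H^0(Y,K_\fn).
\]
Since $Y\to\fg\times\fg$ is proper, the $H^i(Y,K_\fn)$ are finitely generated $P$-modules. They are in fact $A$-modules. Indeed, a linear form $a$ on $\fg$ restricts to a global section of $\un^\vee$, and wedging with this section is a null-homotopy for multiplication by $a([x,y])$.

\begin{prop}\label{prop:vanishing}
We have $H^i(Y,K_\fn)=0$ for $i\neq0$, and $\Ext^i_P(M,P)=0$ for $i\neq n-r$.
\end{prop}
\begin{proof}
Over $\fg^\rs\times\fg$ the map $Y\to\fg\times\fg$ is finite. There $[x,y]$ is a regular section of $\un$, since $\operatorname{ad}x\colon\fb\to\fn$ is onto for $x\in\fb\cap\fg^\rs$. So for $i\neq0$ the $A$-module $H^i(Y,K_\fn)$ is supported where $x\notin\fg^\rs$. By Lemma \ref{lem:dim}(1), its dimension is less than $n+r$.

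By Lemma \ref{lem:split}, Theorem \ref{thm:Bernstein} applies to the proper map $f=(\pi,\nu)\colon X\to\fg\times\ft$, with $N=n+r$. Write the dual variables as $\xi=(y,\eta)\in\fg\times\ft^\vee$, so that $\phi=\langle y,\pi\rangle+\eta(\nu)$. By \eqref{eq:Koszul} and the triviality of $\omega_X$, the complex $\cK$ is the direct image of $K(\Omega_X,d\phi)[-n]$ from $X\times\fg\times\ft^\vee$. We apply Lemma \ref{lem:Koszul}(1) to the cotangent sequence of $X\to G/B$,
\[
 0\to\un\to\Omega_X\to\ub^\vee\to0 .
\]
The image of $d\phi$ in $\ub^\vee$ is the functional $b\mapsto\langle y,b\rangle+\eta(b\bmod\fn)$. As a function of $(y,\eta)$ this is a surjection of vector bundles over $X$, so it is a regular section. It vanishes exactly when $y\in\fn^\perp=\fb$ and $\eta=-\langle y,\cdot\rangle$. Its zero scheme is therefore $Y$. Since $\nu$ is $G$-invariant, the value of $d\phi$ on the vector field generated by $a\in\fg$ is $\langle y,[a,x]\rangle=\langle[x,y],a\rangle$. These vector fields span the tangent spaces of $G/B$, so $d\phi|_Y$ is the section $[x,y]$ of $\un$. We conclude that
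\[
 H^i(Y,K_\fn)\simeq H^{n+i}(X,\cK)
\]
as $P$-modules. This module is finite over both $P$ and $R\supset P$, so it has the same dimension over both. For $i\neq0$ that dimension is less than $N$, and Theorem \ref{thm:Bernstein} forces the module to vanish.

Put $c=\dim\fn=(n-r)/2$, so that $\dim Y=2n-c$. By \eqref{eq:Koszul} we have $K_\fn^\vee\otimes\omega_Y\simeq K_\fn[-c]$. Grothendieck duality \cite{Har} for $Y\to\fg\times\fg$ now gives
\[
 R\mathrm{Hom}_P(M,P)\simeq R\Gamma(Y,K_\fn^\vee\otimes\omega_Y)[-c]\simeq M[-2c].\qedhere
\]
\end{proof}

\subsection{The trace map}
The inclusion of the degree $0$ term of a Koszul complex defines a class in its $H^0$, which we denote by $1$.

\begin{prop}\label{prop:summand}
There is a $P$-linear map $\tau\colon M\to A$ with $\tau(1)=|W|$. Hence $A$ is a direct summand of $M$.
\end{prop}
\begin{proof}
The trivial subbundle $\ft^\vee\otimes\cO_Y\subset\ub^\vee$ is killed by contraction with $[x,y]$. So the kernel of the restriction map $K_\fb\to K_\fn$ has a finite filtration with graded pieces $K_\fn\otimes\Lambda^j\ft^\vee[j]$, $j\geq1$. By Proposition \ref{prop:vanishing} these have cohomology only in negative degrees. Thus $H^0(Y,K_\fb)\simeq M$.

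Let $v$ be the section of $T_X$ on $X\times\fg$ whose restriction to $X\times\{y\}$ is the vector field generated by $-y$. Since $\pi$ is equivariant, $d\pi(v)=[x,y]$. In the sequence
\[
 0\to\ub\to T_X\to T_{G/B}\to0
\]
the image of $v$ is $-y\bmod\fb$. This is a regular section with zero scheme $Y$, and $v|_Y$ is the section $[x,y]$ of $\ub$. Lemma \ref{lem:Koszul}(1) now gives a $P$-linear isomorphism, preserving $1$,
\[
 H^0(X\times\fg,K(T_X,v))\simeq H^0(Y,K_\fb)\simeq M .
\]

Let $K_\fg$ be the Koszul complex of free $P$-modules defined by $[x,y]\in\fg\otimes P$, so that $H^0(K_\fg)=A$. Let $\omega_\pi=\omega_X\otimes\pi^*\omega_\fg^{-1}$. Grothendieck duality provides a trace $\Tr\colon R\Gamma(X,\omega_\pi)\to k[\fg]$. Apply Lemma \ref{lem:Koszul}(2) to $d\pi\colon T_X\to\pi^*T_\fg$ and use the projection formula. This gives the first arrow in
\[
 R\Gamma(X\times\fg,K(T_X,v))\longrightarrow R\Gamma(X,\omega_\pi)\otimes_{k[\fg]}K_\fg\xrightarrow{\ \Tr\otimes1\ }K_\fg .
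\]
Let $\tau\colon M\to A$ be the induced map on $H^0$. By construction, $\tau(1)$ is the image in $A$ of the function $\Tr(\det d\pi)\in k[\fg]$. Over $\fg^\rs$ the map $\pi$ is finite \'etale of degree $|W|$. There $\det d\pi$ is the canonical trivialization of $\omega_\pi$, under which $\Tr$ is the ordinary trace. So $\Tr(\det d\pi)=|W|$ on $\fg^\rs$, and hence on $\fg$.

Finally, $M$ is an $A$-module, and $|W|^{-1}\tau$ is a left inverse to the map $A\to M$, $a\mapsto a\cdot1$.
\end{proof}

\section{Cohen--Macaulayness and normality}

Now $G$ is any connected reductive group with $|W|\in k^\times$, and $p\geq0$.

\begin{lemma}\label{lem:adjoint}
Each of the two assertions of Theorem \ref{thm:main} follows from the case where $G$ is simple of adjoint type.
\end{lemma}
\begin{proof}
The kernel of the isogeny $G\to\overline G=G_{\mathrm{ad}}\times G/G_{\mathrm{der}}$ is the center $Z$ of $G_{\mathrm{der}}$. Its order divides the index of connection, which divides $|W|$ \cite[VI, \S2, no.~4]{Bou}. So the isogeny is \'etale and the Lie algebras agree. The commutator maps the preimage of $\Comm_{\overline G}$ in $G\times G$ to the \'etale group $Z$, and $\Comm_G$ is the fiber over $1$. Hence $\Comm_G\to\Comm_{\overline G}$ is \'etale.

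The group $\overline G$ is a product of a torus and adjoint simple groups. Commuting schemes are compatible with products, and those of a torus are smooth. Products of normal Cohen--Macaulay schemes of finite type over $k$ are normal and Cohen--Macaulay.
\end{proof}

\subsection{The Lie algebra setting}

\begin{thm}\label{thm:Lie}
The scheme $\Comm_\fg$ is normal and Cohen--Macaulay.
\end{thm}
\begin{proof}
We may take $G$ simple of adjoint type. Suppose first that $p>0$. By Propositions \ref{prop:vanishing} and \ref{prop:summand}, $\Ext^i_P(A,P)=0$ for $i\neq n-r$. As $P$ is regular of dimension $2n$, local duality shows that $A$ is Cohen--Macaulay of dimension $n+r$ at every closed point. By Lemma \ref{lem:dim}(2) it is regular in codimension one, so it is normal by Serre's criterion.

For $p=0$, form the commuting scheme of the Lie algebra of the adjoint Chevalley group over $\mathbb{Z}$. The points of $\Spec\mathbb{Z}$ whose fiber is geometrically normal and Cohen--Macaulay form a constructible set \cite[\S9.9]{EGA}. This set contains all primes not dividing $|W|$, so it contains the generic point. Base change from $\mathbb{Q}$ to $k$ finishes the proof.
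\end{proof}

\subsection{The group setting}\label{sec:group}
Let $H$ be a smooth affine group, possibly disconnected, with Lie algebra $\fh$. For a smooth $H$-scheme $U$, define closed subschemes
\[
 I(U)=\{(h,u)\in H\times U\mid hu=u\},\qquad J(U)=\{(y,u)\in\fh\times U\mid v_y(u)=0\},
\]
where $v_y$ is the vector field generated by $y$. For the conjugation actions we have $I(H)=\Comm_H$ and $J(\fh)=\Comm_\fh$. Exchanging the factors identifies $I(\fh)$ with $J(H)$, since both are defined by $\Ad_h(y)=y$.

\begin{lemma}\label{lem:etale}
If an $H$-equivariant map $U\to V$ of smooth schemes is \'etale at $u$, then $I(U)\to I(V)$ and $J(U)\to J(V)$ are \'etale at all points above $u$.
\end{lemma}
\begin{proof}
Replace $U$ by the \'etale locus, which is open and $H$-stable. Then $J(U)=J(V)\times_VU$. Also $I(U)$ is the preimage of the diagonal under the map $I(V)\times_VU\to U\times_VU$, $(h,u)\mapsto(hu,u)$, and the diagonal is open.
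\end{proof}

\begin{thm}\label{thm:group}
The scheme $\Comm_G$ is normal and Cohen--Macaulay.
\end{thm}
\begin{proof}
We may take $G$ simple of adjoint type. Both properties are local in the smooth topology, and we check them at a closed point $(g,h)$. Write $g=su$ and $h=tv$ for the Jordan decompositions, with $s,t$ semisimple. The four factors commute with one another. Put $L=Z_G(t)$ and $H=Z_L(s)$. These are centralizers of diagonalizable subgroups of $G$. So they are smooth, their Lie algebras are $\fl=\fg^t$ and $\fh=\fg^{s,t}$, and their identity components are reductive \cite[A.8.10 and A.8.12]{CGP}.

The conjugation map $G\times^LL\to G$ is \'etale at $[1,h]$, because $1-\Ad_h$ is invertible on $\fg/\fl$. We have $I(G\times^LL)=G\times^L\Comm_L$. So by Lemma \ref{lem:etale} it suffices to treat $\Comm_L$ at $(g,h)$. The same argument in $L$, with the two coordinates exchanged, reduces us to $\Comm_H$ at $(g,h)$. Since $s$ and $t$ are central in $H$, translation reduces us further to $\Comm_H$ at $(u,v)$.

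With $\rho$ as in \S\ref{sec:Lie facts}, define the quasi-logarithm $\lambda\colon G\to\fg$ of Bardsley--Richardson \cite{BR} by
\[
 \langle\lambda(a),x\rangle=\tr\big((\rho(a)-1)\,d\rho(x)\big)\qquad(a\in G,\ x\in\fg).
\]
It is equivariant and $d\lambda_1$ is the identity. The closure of any unipotent class contains $1$, so $\lambda$ is \'etale at every unipotent element. By equivariance it restricts to a map $H\to\fh$. At $u$ and $v$ this restriction is injective on tangent spaces, hence \'etale, as $H$ and $\fh$ are smooth of the same dimension. Two applications of Lemma \ref{lem:etale} show that
\[
 \Comm_H=I(H)\to I(\fh)\simeq J(H)\to J(\fh)=\Comm_\fh
\]
is \'etale at $(u,v)$.

It remains to see that Theorem \ref{thm:Lie} applies to $H^\circ$. If $T_H$ is a maximal torus of $H^\circ$, then the Weyl group of $H^\circ$ embeds in $N_G(T_H)/Z_G(T_H)$. This quotient is a subquotient of $W$, by the conjugacy of maximal tori in $Z_G(T_H)$. Its order is therefore invertible in $k$, and $\Comm_\fh$ is normal and Cohen--Macaulay.
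\end{proof}

\end{document}
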